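\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathsf{A}}
\newcommand{\wA}{\widetilde{\mathsf{A}}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\wM}{\widetilde{\mathcal{M}}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Wb}{\mathbb{W}}
\newcommand{\Xb}{\mathbb{X}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
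\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{situation}[definition]{Situation}
\newtheorem{example}[definition]{Example}
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}
\title{Geometric stabilisation via nodal cameral covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Ng\^o's \emph{Geometric Stabilisation Theorem}, which compares point counts of anisotropic Hitchin fibres for a quasi-split reductive group scheme and for its endoscopic groups. For coefficients of degree greater than twice the genus, a computation with the differential of the Hitchin map shows that the cameral cover is nodal at the generic point of every support in the Decomposition Theorem. This reduces the theorem to a count in semisimple rank one. The argument needs neither Ng\^o's Support Theorem and codimension estimates, nor $p$-adic integration and the duality of Hitchin systems.
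\end{abstract}

\tableofcontents

\section{Introduction}

The Geometric Stabilisation Theorem is the global form of the Fundamental Lemma for Lie algebras. We know of two proofs. The first, by Ng\^o \cite{N10}, rests on his Support Theorem for abelian fibrations. To apply it one needs a codimension estimate for the $\delta$-strata of the Hitchin base, which he obtains in positive characteristic when the coefficient line bundle has large degree compared to $\delta$. He therefore proves the theorem on an open subset, deduces the local Fundamental Lemma by approximation, and then returns to the global statement.

The second proof, by Groechenig, Wyss and Ziegler \cite{GWZ}, replaces perverse sheaves by $p$-adic integration. It combines a volume formula for orbifolds, the duality of Hitchin systems for Langlands dual groups, a description of inertia stacks, Hasse invariants of gerbes and Tate duality, and it passes through the non-standard Fundamental Lemma. See \cite[1.3, 1.4]{GP} for an account of later corrections. The extensions in \cite{HD} and in \cite{FLW,GP} follow the first and the second route respectively.

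This article contains a third proof. Like Ng\^o, and unlike \cite{GWZ}, we use the Decomposition Theorem. We control its supports by a tangent space computation, which is valid on the whole anisotropic locus. What remains is to count points on the Hitchin fibres of nodal cameral covers.

\subsubsection*{Statement of the main results}

Let $X$ be a curve of genus $g$ over $k=\mathbb{F}_q$, let $D$ be a line bundle of degree $d$ with a chosen square root, and let $G$ be a quasi-split reductive group scheme on $X$ with root system $\Phi$. The precise hypotheses are listed in Situation \ref{sit}. They are those of \cite[Section 6]{GWZ}, except that we impose no condition on $d$ or on the existence of smooth cameral covers.

We write $f_G\colon \wM_G\to\wA_G$ for the Hitchin map over the anisotropic base, marked at a point $\infty\in X(k)$. The component group $\pi_0(\Pc_{G,a})$ of the abstract Prym acts on the cohomology of the fibre over $a\in\wA_G(k)$. For a character $\kappa$ of this group we set
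\[
\#^\kappa\wM_{G,a}(k)=\sum_n(-1)^n\operatorname{tr}\big(\mathrm{Frob}_k,H^n_c(\wM_{G,a}\otimes\bar k,\Ql)^\kappa\big),
\]
and we write $\#^{stab}$ if $\kappa=1$. An endoscopic group $H$ of type $\kappa$ has a root system $\Phi_H\subset\Phi$, and its Hitchin base embeds into $\wA_G$ (see Subsection \ref{sub:endo}). Put
\[
r^G_H(D)=\tfrac12\,(|\Phi|-|\Phi_H|)\,d.
\]

\begin{theorem}[{\cite[Th\'eor\`eme 6.4.2]{N10}, \cite[Theorem 1.1]{GWZ}}]\label{main}
In Situation \ref{sit}, let $H$ be the group attached to an endoscopic datum of type $\kappa$. Then every $a\in\wA_H(k)$ satisfies
\begin{equation}\label{gs}
\#^\kappa\wM_{G,a}(k)=q^{r^G_H(D)}\,\#^{stab}\wM_{H,a}(k).
\end{equation}
\end{theorem}

\begin{rmk}
By Riemann--Roch, $\wM_G$ has expected dimension $d\dim G$, and this is its dimension whenever deformations are unobstructed, for instance if $d>2g-2$. So $r^G_H(D)$ is the exponent $\frac12(\dim\wM_G-\dim\wM_H)$ of \cite{GWZ}. In every degree it equals $\dim\Pc_{G,a}-\dim\Pc_{H,a}$. The point counts depend only on coarse moduli spaces, so rigidifying the stacks as in \cite{GWZ} does not change them.
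\end{rmk}

We call a point of $\wA_G$ \emph{nodal} if at each point of $X$ at most one pair of opposite roots vanishes, and the discriminant vanishes to order at most $2$. The main step is the following.

\begin{theorem}[Corollary \ref{cor:nodal}]\label{intro:nodal}
If $d>2g$, the support of every simple perverse constituent of $Rf_{G,*}\Ql$ contains a nodal point.
\end{theorem}

The non-standard identity for the Langlands dual group $\widehat G$ is not needed for Theorem \ref{main}, but it follows in the same way.

\begin{theorem}[{\cite[8.8]{N10}, \cite[Theorem 1.3]{GWZ}}]\label{nonstd}
For $a\in\wA_G(k)\cong\wA_{\widehat G}(k)$ one has $\#^{stab}\wM_{G,a}(k)=\#^{stab}\wM_{\widehat G,a}(k)$.
\end{theorem}

\subsubsection*{Structure of the proof}

Section \ref{sec:supp} starts from a general principle: a tangent vector to the base which lifts to every point of the fibre is tangent to the supports. This is a form of the method of higher discriminants of Migliorini and Shende \cite{MS18}. The method was used in \cite{MS13,MSV} to reduce identities for Hilbert schemes and compactified Jacobians of planar curves to the nodal case, and in \cite{dCHM} for the $\mathrm{GL}_n$ Hitchin system over $\mathbb{C}$. These papers are the closest precedents for our argument. Singular supports are studied in the setting of affine Springer fibres by Bouthier \cite{Bou}.

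After recalling the Hitchin system in Section \ref{sec:higgs}, we prove Theorem \ref{intro:nodal} in Section \ref{sec:diff}. Near a point of $X$, the characteristic polynomial $a$ comes from a Puiseux series $\gamma$ in the Cartan subalgebra, and a tangent vector at $a$ comes from a variation $\xi$ of $\gamma$. We show that the tangent vectors with $\val\xi>-1$ everywhere lift to all Higgs bundles over $a$. At the generic point of a support they are therefore derivations of its function field. After imposing one linear condition, such a derivation can be applied to the coefficients of $\gamma$, and then $\val\alpha(\xi)\geq\val\alpha(\gamma)$ for every root $\alpha$. If $a$ is not nodal, these inequalities amount to at least two conditions, which is a contradiction.

This reasoning is modelled on the classical proof that a general member of a Severi variety is nodal \cite{Z,DH}, with $\val\xi>-1$ in the role of the adjoint conditions. The inequalities describe tangent spaces to the root valuation strata of \cite{GKM}. In positive characteristic such arguments are usually obstructed by inseparability (see \cite[Section 4]{MS18}). Here the single linear condition removes the obstruction. To our knowledge this argument, and the resulting Theorem \ref{intro:nodal}, are new.

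Section \ref{sec:count} writes $\#^\kappa\wM_{G,a}(k)$ as a product of local factors and evaluates them at nodes and at split places. These computations are variants of \cite[8.2--8.5]{N10}, and go back to Labesse--Langlands \cite{LL} and to Harish-Chandra's descent formula. We include proofs. Section \ref{sec:proof} deduces Theorem \ref{main} for $d>2g$ by Ng\^o's continuation argument, and for all $d$ by adding a split place to $D$.

The facts about Higgs bundles which we quote are collected in Section \ref{sec:higgs}. They are foundational material on which both earlier proofs also rely. We use no result of \cite{GWZ}, and nothing from Sections 7 and 8 of \cite{N10}.

\section{Supports}\label{sec:supp}

Let $B$ be a variety over a finite field $k$. The \emph{supports} of $\Lc\in D^b_c(B,\Ql)$ are the supports of the simple constituents of the perverse cohomology sheaves of $\Lc_{\bar k}$. They are irreducible closed subsets of $B_{\bar k}$.

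\subsection{Tangent vectors to supports}

Let $f\colon\Mc\to B$ be a proper morphism from a smooth Deligne--Mumford stack. The complex $Rf_*\Ql$ is pure. By the Decomposition Theorem \cite[5.3.8, 5.4.5]{BBD} it is, over $\bar k$, a direct sum of shifted simple perverse sheaves.

\begin{lemma}[{cf.\ \cite{MS18}}]\label{lem:tangent}
Let $Z$ be a support of $Rf_*\Ql$ with function field $K$. Let $\Omega$ be an algebraic closure of $K$ and $a\in Z(\Omega)$ the geometric generic point. Suppose that a tangent vector $\partial\in T_aB=\mathrm{Der}_{\bar k}(\Oo_{B_{\bar k},Z},\Omega)$ lies in the image of $df_m$ for every $m\in\Mc_a(\Omega)$. Then $\partial$ factors through a derivation $K\to\Omega$.
\end{lemma}

\begin{proof}
We work over $\bar k$ and freely shrink $B$ around the generic point of $Z$. If the claim fails, there is a function $s$ on $B$ which vanishes on $Z$ and has $\partial s\neq0$. Then $s\circ f$ has no critical point on $\Mc_a$. Since $f$ is proper, we may shrink $B$ so that $s\circ f$ is smooth. By smooth and proper base change, the vanishing cycles of $Rf_*\Ql$ along $s$ are zero.

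However, $Rf_*\Ql$ has a non-zero direct summand supported on $Z\subset s^{-1}(0)$. The nearby cycles of this summand are zero, so its vanishing cycles are not.
\end{proof}

\subsection{Continuation of trace identities}

\begin{lemma}\label{lem:cont}
Let $\Lc_1,\Lc_2\in D^b_c(B,\Ql)$, and let $U\subset B$ be an open subset which meets all their supports. Suppose that their Frobenius traces agree on $U(k')$ for every finite extension $k'/k$. Then they agree on $B(k)$.
\end{lemma}

\begin{proof}
The Grothendieck group of $D^b_c(B,\Ql)$ is free on the simple perverse sheaves. Those which are non-zero on $U$ restrict to pairwise non-isomorphic simple perverse sheaves \cite[1.4.26]{BBD}, and $[\Lc_1]-[\Lc_2]$ is a combination of these. Its restriction to $U$ vanishes by Chebotarev's theorem \cite[1.1.2]{Lau}. Hence $[\Lc_1]=[\Lc_2]$.
\end{proof}

\section{Preliminaries on Higgs bundles}\label{sec:higgs}

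This section fixes notation and states the results of Ng\^o that we use.

\subsection{Quasi-split groups and the Hitchin map}

\begin{situation}\label{sit}
\begin{enumerate}[(a)]
\item $X$ is a smooth, projective, geometrically connected curve of genus $g$ over the finite field $k=\mathbb{F}_q$ of characteristic $p$, and $\infty\in X(k)$.
\item $D=(D')^{\otimes2}$ is a line bundle on $X$ of degree $d$.
\item $\Gb$ is a pinned split reductive group over $k$, with maximal torus $\Tb$, roots $\Phi$ and Weyl group $\Wb$. The Lie algebras of $\Gb$ and $\Tb$ are $\bg$ and $\bt$.
\item $\Theta\subset\Out(\Gb)$ is a finite subgroup, $\rho\to X$ is a $\Theta$-torsor with a chosen $k$-point above $\infty$, and $G=\Gb\times^\Theta\rho$.
\item The order of $\Gamma=\Wb\rtimes\Theta$ is prime to $p$.
\end{enumerate}
\end{situation}

Condition (e) has the following standard consequences. The ring $k[\bg]^{\Gb}=k[\bt]^{\Wb}$ is a polynomial ring. We write $\chi\colon\bg\to\bc=\bt/\Wb$ for the Chevalley map and for its restriction to $\bt$ (see \cite[Section 1]{N10} and \cite[Section 4]{BC}). There is a non-degenerate invariant bilinear form $\langle\,,\rangle$ on $\bg_{\bar k}$ \cite[I.5]{SS}. The stabiliser in $\Wb$ of a point of $\bt$ is generated by the reflections in the roots vanishing there \cite{St}.

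We denote a root and its differential by the same letter. Roots are non-zero on $\bt$, and two roots $\alpha\neq\pm\beta$ are linearly independent on $\bt$. Indeed, the determinant $4-\alpha(\beta^\vee)\beta(\alpha^\vee)$ lies in $\{1,2,3,4\}$, and equals $3$ only if $s_\alpha s_\beta$ has order $3$.

Let $\Mc_G$ be the stack of Higgs bundles $(E,\theta)$, where $E$ is a $G$-torsor and $\theta\in H^0(X,\ad(E)\otimes D)$. The quotient $\mathfrak{c}_D=(\rho\times_X(\bt\otimes D))/\Gamma$ is the twist of $\bc$ by $\rho$ and $D$. Its sections form the Hitchin base $\A_G$, and $\chi$ induces the Hitchin map $\Mc_G\to\A_G$.

The \emph{cameral cover} $\Cc_a\to X$ of $a\in\A_G$ is the pullback of $\rho\times_X(\bt\otimes D)\to\mathfrak{c}_D$ along $a$. It is a $\Gamma$-torsor where $a$ is regular semisimple. If this locus is non-empty, we let $S$ be the twist of $\Tb$ by the generic fibre of $\Cc_a$. A geometric point $a\in\A_G(\Omega)$ is \emph{anisotropic} if $S$ has no non-trivial cocharacter over $\Omega(X)$.

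The scheme $\wA_G$ parametrises anisotropic points $a$ together with a regular element $\widetilde\infty\in\bt\otimes D_\infty$ above $a(\infty)$. It is \'etale over $\A_G$. We usually omit $\widetilde\infty$ from the notation, and write $f_G\colon\wM_G\to\wA_G$ for the base change of the Hitchin map.

\subsection{The abstract Prym}

The regular centraliser $J_a$ is a smooth commutative group scheme on $X$ with generic fibre $S$. It acts on every Higgs bundle over $a$. Hence the stack $\Pc_a=\Pc_{G,a}$ of $J_a$-torsors acts on $\wM_{G,a}$.

\begin{proposition}[Ng\^o]\label{prop:basic}
\begin{enumerate}[(a)]
\item Two regular Higgs bundles over $a$ are \'etale-locally isomorphic, and their sheaf of automorphisms is $J_a$. The Kostant section attached to $D'$ gives an everywhere regular Higgs bundle $(E_0,\theta_0)$ over $a$ \cite[2.1, 2.2, 4.2.4]{N10}.
\item $J_a$ is an open subgroup of the $X$-group scheme of $\Gamma$-equivariant maps $\Cc_a\to\Tb$, with equality where $a$ is regular semisimple \cite[2.4.7]{N10}.
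\item Over $\wA_G$, the stacks $\Pc_G$ and $\wM_G$ are Deligne--Mumford of finite type, and $f_G$ is proper \cite[6.1]{N10}. If $d>2g-2$, then $\wM_G$ is smooth \cite[4.14.1]{N10}.
\end{enumerate}
\end{proposition}

Fix $a\in\wA_G(k)$. Let $F=\bar k(X)$, with completions $F_x\supset\Oo_x$ for $x\in X(\bar k)$ and ring of ad\`eles $\Ab$. Let $U_x$ be the maximal bounded subgroup of $S(F_x)$. The group $S(F)\cap\prod_xU_x$ is finite because $a$ is anisotropic. We trivialise $E_0$ and $D$ over the completed local ring of each closed point of $X$, and consider the affine Springer fibres
\[
\Xc_x=\{h\in G(F_x)/G(\Oo_x)\mid \Ad(h)^{-1}\theta_0\text{ is integral}\}.
\]
They have a base point $e$ and an action of $S(F_x)$, which is trivial on $J_a(\Oo_x)$.

\begin{proposition}[{\cite[Sections 4, 6]{N06}, \cite[3.3, 3.8, 4.8, 4.10, 4.15]{N10}}]\label{prop:adelic}
\begin{enumerate}[(a)]
\item The sets of $\bar k$-points of the coarse moduli spaces of $\wM_{G,a}$ and $\Pc_a$ are
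\[
M=S(F)\backslash\textstyle\prod'_x\Xc_x\qquad\text{and}\qquad P=S(F)\backslash S(\Ab)/\prod_xJ_a(\Oo_x),
\]
compatibly with Frobenius and with the action of $P$ on $M$.
\item $U_x/J_a(\Oo_x)$ is an affine algebraic group acting algebraically on $\Xc_x$. The quotient $P^\flat=S(F)\backslash S(\Ab)/\prod_xU_x$ of $P$ is the algebraic group classifying torsors under the finite type N\'eron model of $S$. Its neutral component is an abelian variety.
\item The map $S(\Ab)\to\pi_0(P)$ factors through the degree map $S(\Ab)\to\Xb_*(S)_{\mathrm{Gal}(F^{sep}/F)}$. The latter depends only on $S$. It sends $\lambda(u)$ to the class of $\lambda$, for every cocharacter $\lambda$ of $S$ over $F_x$ and every uniformiser $u$ of $F_x$.
\end{enumerate}
\end{proposition}

Part (a) is Weil's ad\`elic description of bundles, combined with the vanishing of $H^1(F,S)$. The point $\widetilde\infty$ identifies $J_a$ with $\Tb$ on the formal disc at $\infty$. Modifying the trivial torsor there by $\lambda(u)$ defines a homomorphism $\Xb_*(\Tb)\to\Pc_G(\wA_G)$. By (c) it induces a surjection $\Xb_*(\Tb)\to\pi_0(P)$. In particular, every component of $P$ has a $k$-point.

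\begin{construction}\label{cons:K}
Through this homomorphism $\Xb_*(\Tb)$ acts on $Rf_{G,*}\Ql$. This complex has a finite-dimensional endomorphism algebra, so it splits into generalised eigen-summands $\Kc_G^\kappa$, indexed by characters $\kappa\colon\Xb_*(\Tb)\to\Ql^\times$. On the stalk at $a$ the action factors through the finite group $\pi_0(\Pc_a)$. So the stalk of $\Kc_G^\kappa$ vanishes unless $\kappa$ factors through $\pi_0(\Pc_a)$, and in that case its Frobenius trace is $\#^\kappa\wM_{G,a}(k)$.
\end{construction}

\subsection{Endoscopic groups}\label{sub:endo}

Let $\kappa\colon\Xb_*(\Tb)\to\Ql^\times$ be a character of finite order. Let $\mathbb{H}$ be the split group with maximal torus $\Tb$, roots $\Phi_H=\{\alpha\in\Phi\mid\kappa(\alpha^\vee)=1\}$ and the corresponding coroots. The stabiliser of $\kappa$ in $\Gamma$ is $\Gamma_H=\Wb_H\rtimes\Theta_H$, where $\Theta_H$ is the subgroup preserving the positive roots in $\Phi_H$.

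\begin{definition}
An \emph{endoscopic datum} of type $\kappa$ is a $\Theta_H$-torsor $\rho_\kappa\to X$ with a $k$-point above $\infty$, together with a pointed equivariant map $\rho_\kappa\to\rho$. Its \emph{endoscopic group} is $H=\mathbb{H}\times^{\Theta_H}\rho_\kappa$.
\end{definition}

These are the endoscopic data that split at $\infty$. As the torsors are pointed, nothing is lost by working with $\Theta$ in place of $\Out(\Gb)$. The characters $\kappa$ and $\kappa^{-1}$ have the same data, so sign conventions play no role in Theorem \ref{main}.

The group $H$ again satisfies the conditions of Situation \ref{sit}. The map $\rho_\kappa\to\rho$ and the inclusion $\Gamma_H\subset\Gamma$ induce $\mathfrak{c}_{H,D}\to\mathfrak{c}_D$. We replace $\wA_H$ by the open subset where $\widetilde\infty$ is regular for $G$, and obtain $\nu\colon\wA_H\to\wA_G$. Generically the cameral cover of $\nu(a)$ is induced from that of $a$. Therefore \emph{$a$ and $\nu(a)$ have the same torus $S$}.

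\begin{proposition}[{\cite[6.3.2, 6.3.3]{N10}}]\label{prop:endo}
The map $\nu$ is a closed immersion. The locus in $\wA_G$ where $\kappa$ factors through $\pi_0(\Pc_{G,a})$ is closed, and $\nu(\wA_H)$ is an open and closed subset of it.
\end{proposition}

\section{The differential of the Hitchin map and nodal cameral covers}\label{sec:diff}

In this section we prove Theorem \ref{intro:nodal}. We fix an algebraically closed field $\Omega\supset\bar k$ and a point $a\in\wA_G(\Omega)$, and extend scalars to $\Omega$.

\subsection{Branches and adjoint conditions}

Let $x\in X(\Omega)$ have completed local ring $\Omega[[u]]$. We normalise valuations by $\val u=1$. After trivialising $\rho$ and $D$ we have $a\in\bc(\Omega[[u]])$. The map $\bt\to\bc$ is finite and generically a $\Wb$-torsor, and $n=|\Wb|$ is prime to $p$. So there is $\gamma\in\bt[[u^{1/n}]]$ with $\chi(\gamma)=a$. We call $\gamma$ a \emph{branch} of $a$ at $x$. Other choices change it by an element of $\Gamma$ and by a unit.

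A generator of the Galois group of $\Omega((u^{1/n}))$ over $\Omega((u))$ sends $\gamma$ to $w\gamma$, where $w\in\Wb$ is the \emph{local monodromy}. The discriminant of $a$ is a section of $D^{\otimes|\Phi|}$, and its order at $x$ is
\[
d_x=\sum_{\alpha\in\Phi}\val\alpha(\gamma).
\]
In particular $\sum_xd_x=|\Phi|\,d$.

\begin{definition}
The point $a$ is \emph{nodal} if for every $x$ at most one pair $\pm\alpha$ of roots has $\val\alpha(\gamma)>0$, and this pair has $\val\alpha(\gamma)\leq1$.
\end{definition}

The condition fails at $x$ if and only if $d_x\geq3$ or $a(x)$ lies in the image of the intersection of two root hyperplanes. This is closed in $(x,a)$, and $X$ is proper. So the nodal points form an open subset of $\wA_G$.

\begin{construction}\label{cons:V}
We have $T_a\wA_G=H^0(X,\Nc)$, where $\Nc=a^*T_{\mathfrak{c}_D/X}$. Let $\pi\colon Y\to X$ be the normalisation of $\Cc_a$. Since $\bt\to\bc$ is \'etale over the regular semisimple locus, rational sections $\dot a$ of $\Nc$ correspond to $\Gamma$-equivariant rational sections $\xi$ of $\bt\otimes\pi^*D$. Locally the correspondence reads
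\[
\dot a=d\chi_\gamma(\xi).
\]
We let $\Vc$ be the sheaf of rational sections of $\Nc$ which satisfy $\val\xi>-1$ at every point.
\end{construction}

To describe $\Vc$ near $x$, decompose $\bt$ into the eigenspaces $\bt(i)$ of $w$, indexed by $i\in\frac1n\Zb/\Zb$. Equivariance means that $\xi=\sum_{i\in\frac1n\Zb}\xi_iu^i$ with $\xi_i\in\bt(i)$. Thus $\Vc$ is a vector bundle, whose completion at $x$ is the free $\Omega[[u]]$-module on $\bigoplus_{-1<i\leq0}\bt(i)u^i$. This has two consequences. First, the maps
\[
j_0(\xi)=\sum_{-1<i\leq0}\xi_i\qquad\text{and}\qquad j_1(\xi)=\sum_{0<i\leq1}\xi_i
\]
identify $\Vc/\Vc(-2x)$ with $\bt\oplus\bt$. Second, the dual module is free on $\bigoplus_{-1<i\leq0}\bt(i)^*u^{-i}$, where all exponents are non-negative. Hence
\begin{equation}\label{dual}
\Vc^\vee\subset\pi_*(\bt^*\otimes\pi^*D^{-1}).
\end{equation}

\begin{example}
For $\SL_2$ we may take $a=\gamma^2\in H^0(X,D^{\otimes2})$. Then $\dot a=2\gamma\xi$ and $\Vc=D^{\otimes2}(-\sum_x\lfloor d_x/2\rfloor x)$. If $d_x\geq3$, then $\Vc$ contains two independent directions which lower the order of $a$ at $x$. Moving the point $x$ accounts for at most one of them.
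\end{example}

\begin{lemma}\label{lem:jets}
If $d>2g$, then $(j_0,j_1)\colon H^0(X,\Vc)\to\bt\oplus\bt$ is surjective for every $x$.
\end{lemma}

\begin{proof}
By Serre duality and \eqref{dual}, the dual of $H^1(X,\Vc(-2x))$ embeds into $\bt^*\otimes H^0(Y,\pi^*(D^{-1}\otimes\omega_X(2x)))$. This space is zero, because $D^{-1}\otimes\omega_X(2x)$ has degree $2g-d<0$.
\end{proof}

\subsection{Lifting tangent vectors}

\begin{lemma}\label{lem:lift}
We have $\Vc\subset\Nc$. For every Higgs bundle $(E,\theta)$ over $a$, the image of the differential of $f_G$ at $(E,\theta)$ contains $H^0(X,\Vc)$.
\end{lemma}

\begin{proof}
We first show that the image of the map of sheaves $d\chi_\theta\colon\ad(E)\otimes D\to\Nc$ contains $\Vc$. We check this over the completion at a point $x$, where we trivialise $E$. The image is a lattice, since $\chi$ is smooth at regular elements. So it suffices to show that an $\Omega((u))$-linear form $\eta$ which is integral on $d\chi_\theta(\bg[[u]])$ is integral on $\Vc$.

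By assumption, $\eta\circ d\chi_\theta=\langle y,-\rangle$ for some $y\in\bg[[u]]$. Over an algebraic closure of $\Omega((u))$, choose $h\in\Gb$ with $\Ad(h)\theta=\gamma$, and put $y'=\Ad(h)y$. Then $\eta\circ d\chi_\gamma=\langle y',-\rangle$ on $\bg$. This form is $\Tb$-invariant, so $y'$ lies in $\bt$. As $\chi(y')=\chi(y)$ is integral and $\bt\to\bc$ is finite, $y'$ is integral. For a section $\dot a=d\chi_\gamma(\xi)$ of $\Vc$, the element $\eta(\dot a)=\langle y',\xi\rangle$ therefore has valuation $>-1$. It lies in $\Omega((u))$, so it is integral.

Now let $\dot a\in H^0(X,\Vc)$. Cover $X$ by two affine opens $X_1,X_2$ such that $a$ is regular semisimple on $X_1\cap X_2$. By the first step we can write $\dot a=d\chi_\theta(\dot\theta_i)$ on $X_i$. On $X_1\cap X_2$ the kernel of $d\chi_\theta$ is $[\ad(E),\theta]$, so $\dot\theta_2-\dot\theta_1=[z,\theta]$ for a section $z$ of $\ad(E)$. Over $\Omega[\varepsilon]/(\varepsilon^2)$, glue the Higgs bundles $(E|_{X_i},\theta+\varepsilon\dot\theta_i)$ by the automorphism $1+\varepsilon z$. The result is a deformation of $(E,\theta)$ over $a+\varepsilon\dot a$.
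\end{proof}

\subsection{The generic point of a support}

\begin{theorem}\label{thm:generic}
Assume $d>2g$. Let $a\in\wA_G(\Omega)$ be the geometric generic point of a support of $Rf_{G,*}\Ql$, and let $\gamma$ be a branch of $a$ at a point $x\in X(\Omega)$. Let $\alpha$ and $\beta$ be any linear forms on $\bt$ defined over $\bar k$.
\begin{enumerate}[(a)]
\item If $\val\alpha(\gamma)>0$ and $\val\beta(\gamma)>0$, then $\alpha$ and $\beta$ are linearly dependent.
\item If $\val\alpha(\gamma)>1$, then $\alpha=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ be the function field of the support, so that $\Omega=\bar K$, and put $V=H^0(X,\Vc)$. By Lemmas \ref{lem:lift} and \ref{lem:tangent}, every $\dot a\in V$ is given by a $\bar k$-derivation $\partial\colon K\to\Omega$, which depends $\Omega$-linearly on $\dot a$.

The assertions do not depend on the local choices, so we may make these over $\bar k$. Choose an affine \'etale $X'\to X_{\bar k}$ with a point $x'\in X'(\Omega)$ above $x$, trivialisations of $\rho$ and $D$ on $X'$, and an \'etale function $z$ on $X'$. Put $c=z(x')\in\Omega$ and $u=z-c$. Let $\sum b_iT^i$ be the minimal polynomial of $c$ over $K$, which may be inseparable. Define
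\[
V'=\Big\{\dot a\in V\ \Big|\ \sum\partial(b_i)c^i=0\Big\}.
\]
This subspace has codimension at most one.

Let $\dot a\in V'$. The equation defining $V'$ says exactly that $\partial$ extends to $K(c)$ with $\partial c=0$. It then extends to the separable closure $L$ of $K(c)$ in $\Omega$. Since $z$ is \'etale, $x'$ is defined over $L$, so that $a\in\bc(L[[u]])$. As $L$ is separably closed and $p\nmid n$, every $\Wb$-torsor over $L((u))$ splits over $L((u^{1/n}))$. Hence $\gamma$ has coefficients in $L$.

Let $\partial$ act coefficientwise on $L[[u^{1/n}]]$. This derivation kills $z=u+c$. It therefore kills the expansions of all functions on $X'$, because $\Oo(X')$ is \'etale over $\bar k[z]$. The coordinates of $a$ lie in $\Oo(X')\otimes_{\bar k}K$, and those of $\dot a$ are their images under $1\otimes\partial$. So $\partial$ sends the expansion of $a$ to that of $\dot a$. Differentiating $a=\chi(\gamma)$ gives $\dot a=d\chi_\gamma(\partial\gamma)$, that is, $\xi=\partial\gamma$. Since $\alpha$ is defined over $\bar k$, we get $\alpha(\xi)=\partial(\alpha(\gamma))$, and hence
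\[
\val\alpha(\xi)\geq\val\alpha(\gamma)\qquad\text{for all }\dot a\in V'.
\]

Thus $\alpha\circ j_0$ vanishes on $V'$ if $\val\alpha(\gamma)>0$, and $\alpha\circ j_1$ also vanishes on $V'$ if $\val\alpha(\gamma)>1$. The same holds for $\beta$. By Lemma \ref{lem:jets} the image of $V'$ in $\bt\oplus\bt$ has codimension at most one, so any two linear forms vanishing on it are dependent. For (a) apply this to $(\alpha,0)$ and $(\beta,0)$. For (b) apply it to $(\alpha,0)$ and $(0,\alpha)$.
\end{proof}

\begin{corollary}\label{cor:nodal}
Assume $d>2g$, and let $U\subset\wA_G$ be the nodal locus. Every support of $Rf_{G,*}\Ql$ meets $U$. For an endoscopic group $H$, every support of $Rf_{H,*}\Ql$ meets $\nu^{-1}(U)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:generic} to $G$ and to $H$, in both cases taking for $\alpha,\beta$ the roots of $\Gb$. In the second case, note that a branch of $a$ is also a branch of $\nu(a)$.
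\end{proof}

\section{Point counts of Hitchin fibres}\label{sec:count}

We fix $a\in\wA_G(k)$ and use the notation of Proposition \ref{prop:adelic}. Let $\kappa$ be a character of $\pi_0(P)$, which we also view as a character of $S(\Ab)$. It is invariant under the Frobenius $\sigma\in\mathrm{Gal}(\bar k/k)$. For each closed point $v$ of $X$ we choose $x\in X(\bar k)$ above it, and put $q_v=q^{\deg v}$ and $\sigma_v=\sigma^{\deg v}$. No condition on $d$ is needed in this section.

\subsection{A product formula}

For an abelian group $B$ with a Frobenius action, let $\mu(B)=|B^\sigma|/|B_\sigma|$ be the ratio of the orders of invariants and coinvariants, provided both are finite. This Herbrand quotient is multiplicative in short exact sequences and equals $1$ on finite groups. If $B$ is a commutative algebraic group, then by Lang's theorem $\mu(B)$ is the number of rational points of its neutral component. For groups attached to $x$ we form $\mu$ with respect to $\sigma_v$.

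\begin{definition}
Let $o$ be an $S(F_x)$-orbit in $\Xc_x$. Its stabiliser $U_o$ is bounded, so $J_a(\Oo_x)\subset U_o\subset U_x$. We call $o$ \emph{relevant} if $\sigma_vo=o$ and $\kappa(U_o)=1$. In this case choose $y\in o$ and $b_o\in S(F_x)$ with $\sigma_vy=b_oy$. The value $\kappa(b_o)$ is independent of these choices, and we set
\[
O^\kappa_v=\sum_{o\text{ relevant}}\kappa(b_o)\,\mu(U_x/U_o).
\]
\end{definition}

By Proposition \ref{prop:basic}(a), the regular points of $\Xc_x$ form the orbit of $e$, which has stabiliser $J_a(\Oo_x)$. If $d_x=0$, all points are regular and $J_a(\Oo_x)=U_x$, so that $O_v^\kappa=1$.

\begin{proposition}\label{prop:product}
The sums $O_v^\kappa$ are finite, and
\[
\#^\kappa\wM_{G,a}(k)=\mu(P^\flat)\prod_vO^\kappa_v.
\]
\end{proposition}

\begin{proof}
Let $t$ run through $k$-rational representatives of the components of $P$. The Grothendieck--Lefschetz formula for the twists of $M$ by these elements gives
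\begin{equation}\label{lef}
\#^\kappa\wM_{G,a}(k)=\frac1{|\pi_0(P)|}\sum_t\kappa(t)\,\big|\{m\in M\mid\sigma m=tm\}\big|.
\end{equation}
Only $\sigma$-stable $P$-orbits contribute. Let $Pm_0\cong Q=P/R$ be one, with $\sigma m_0=bm_0$. For $y\in Q$, the point $m=ym_0$ satisfies $\sigma m=tm$ if and only if $\sigma(y)y^{-1}=tb^{-1}$. This equation has $|Q^\sigma|$ solutions if $t=b$ in $Q_\sigma$, and none otherwise. By Lang's theorem $P_\sigma=\pi_0(P)$, so $Q_\sigma$ is the quotient of $\pi_0(P)$ by the image of $R$. Hence the orbit contributes $\kappa(b)\mu(Q)$ to \eqref{lef} if $\kappa(R)=1$, and $0$ otherwise. We also see that every stable orbit meets one of the finite sets in \eqref{lef}, so there are finitely many stable orbits.

By Proposition \ref{prop:adelic}(a), a $P$-orbit is a family of local orbits $o_x\subset\Xc_x$, and $R$ is the image of $\prod_xU_{o_x}$. A $\sigma$-stable family amounts to a $\sigma_v$-stable orbit $o$ at the chosen point $x$ above each $v$. Let $m_0$ have components $y,\sigma y,\dots,\sigma^{\deg v-1}y$ above $v$, where $y\in o$ and $y=e$ for almost all $v$. This shows $\kappa(b)=\prod_v\kappa(b_o)$ when $\kappa(R)=1$. Finally, in the exact sequence
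\[
\prod_{x\in X(\bar k)}U_x/U_{o_x}\longrightarrow Q\longrightarrow P^\flat\longrightarrow1
\]
the first map has finite kernel, because $S(F)\cap\prod_xU_x$ is finite. Therefore $\mu(Q)=\mu(P^\flat)\prod_v\mu(U_x/U_o)$. Summing over all stable families gives the formula.
\end{proof}

\subsection{The local factors at split places and at nodes}

\begin{construction}\label{cons:iwasawa}
Suppose that $S$ splits over $F_x$. Equivalently, the local monodromy is trivial, and a branch $\gamma$ lies in $\bt(\Oo_x)$. By Hilbert's Theorem 90, $\theta_0$ is conjugate to $\gamma$ under $\Gb(F_x)$. We use this to replace $(\theta_0,S)$ by $(\gamma,\Tb)$. Then $U_x=\Tb(\Oo_x)$, and $\kappa(U_x)=1$ by Proposition \ref{prop:adelic}(c).

Let $N$ be the unipotent radical of the Borel subgroup of $\Gb$, and denote the root homomorphisms by $n_\beta$. By the Iwasawa decomposition,
\[
\Xc_x=\bigsqcup_{\lambda\in\Xb_*(\Tb)}\lambda(u)\,\Xc^0,\qquad \Xc^0=\{h\in N(F_x)/N(\Oo_x)\mid\Ad(h)^{-1}\gamma-\gamma\text{ is integral}\}.
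\]
So the $\Tb(F_x)$-orbits in $\Xc_x$ correspond to the $U_x$-orbits in $\Xc^0$, with the same stabilisers.

Filter $N$ by a central series whose successive quotients are the root groups. In a quotient of $N$ where $n_\beta$ is central, multiplying $h$ by $n_\beta(y)$ changes $\Ad(h)^{-1}\gamma-\gamma$ by $y\beta(\gamma)$ times the root vector. Hence $\Xc^0$ maps to a point by a tower of surjections, one for each positive root $\beta$, whose fibres are torsors under $\beta(\gamma)^{-1}\Oo_x/\Oo_x$.
\end{construction}

\begin{lemma}\label{lem:split}
If $S$ splits over the completion of $k(X)$ at $v$, then $O^\kappa_v=q_v^{d_x/2}$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts faithfully on $\Xb_*(\Tb)$, so the generic fibre of $\Cc_a$ splits over this completion. We can thus carry out Construction \ref{cons:iwasawa} compatibly with $\sigma_v$. Since $U_x$ is connected, Lang's theorem shows that a $\sigma_v$-stable $U_x$-orbit in $\Xc^0$ has exactly $\mu(U_x/U_o)$ fixed points. In particular we may take $b_o=1$. So $O_v^\kappa$ is the number of fixed points of $\sigma_v$ on $\Xc^0$, which is $\prod_{\beta>0}q_v^{\val\beta(\gamma)}$.
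\end{proof}

Now let $a$ be nodal and $d_x>0$, and let $\alpha$ be the positive root with $\val\alpha(\gamma)=d_x/2$. The local monodromy $w$ fixes $\gamma(0)$, so it is $1$ or $s_\alpha$. If $w=1$, then $\val\alpha(\gamma)\in\Zb$. If $w=s_\alpha$, then $\alpha(\gamma)$ is conjugate to its negative, and $\val\alpha(\gamma)\in\frac12+\Zb$.

Thus for $d_x=2$ the torus $S$ splits over $F_x$, and we may view $\alpha$ as a character of $S$. Frobenius preserves the pair $\pm\alpha$. We define $\epsilon_v=\pm1$ by $\sigma_v\alpha=\epsilon_v\alpha$.

\begin{lemma}\label{lem:node}
If $a$ is nodal, then
\[
O^\kappa_v=\begin{cases}1&\text{if }d_x\leq1,\\ q_v+1-\epsilon_v&\text{if }d_x=2\text{ and }\kappa(\alpha^\vee(u))=1,\\ q_v&\text{if }d_x=2\text{ and }\kappa(\alpha^\vee(u))\neq1.\end{cases}
\]
\end{lemma}

\begin{proof}
We have already treated $d_x=0$. Let $d_x=1$. We claim that every $\theta\in\bg(\Oo_x)$ over $a$ is regular. The semisimple part of $\theta(0)$ is conjugate to $\gamma(0)$, whose centraliser has semisimple rank one. If $\theta(0)$ is not regular, it is therefore semisimple, and we may assume $\theta(0)=\gamma(0)$. The differential of the discriminant at this point of $\bg$ kills the root spaces, by $\Tb$-invariance. It also kills $\bt$, on which the discriminant is divisible by $\alpha^2$. This forces $d_x\geq2$ and proves the claim.

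So $\Xc_x$ is the orbit of $e$, with stabiliser $J_a(\Oo_x)$. The map $\bt/s_\alpha\to\bc$ is \'etale at $\gamma(0)$, so the completed local rings of $\Cc_a$ above $x$ are isomorphic to $\Oo_x[\alpha(\gamma)]=\bar k[[u^{1/2}]]$. As they are normal, $U_x$ is the group of equivariant maps $\Cc_a\to\Tb$ over $\Oo_x$. By Proposition \ref{prop:basic}(b), $J_a(\Oo_x)$ has finite index in $U_x$. Hence $O_v^\kappa=1$.

Let $d_x=2$. By Construction \ref{cons:iwasawa}, $\Xc^0$ consists of the points $y_c=n_\alpha(c/u)$ with $c\in\bar k$. An element $t\in U_x$ multiplies $c$ by $\alpha(t(0))$. So there are two orbits: the orbit $o_0$ of the non-regular point $y_0$, with stabiliser $U_x$, and the orbit $o_1$ of $y_1$. The regular point $e$ lies in $o_1$. After changing the conjugation by an element of $\Tb(F_x)$ we have $e=y_1$. Both orbits are relevant. The group $U_x/U_{o_1}$ is a one-dimensional torus, which is split if and only if $\epsilon_v=1$. Since $\sigma_ve=e$, the orbit $o_1$ contributes $q_v-\epsilon_v$.

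It remains to find $b_{o_0}$. A computation in $\SL_2$ gives $y_c=\alpha^\vee(u)^{-1}n_{-\alpha}(c^{-1}u^{-1})y_0$ for $c\neq0$. So the curve $s\mapsto\alpha^\vee(s)e=y_{s^2}$ in the affine Grassmannian has limit $y_0$ at $s=0$ and limit $\alpha^\vee(u)^{-1}y_0$ at $s=\infty$. Frobenius fixes $e$ and multiplies $\alpha^\vee$ by $\epsilon_v$.

If $\epsilon_v=1$, Frobenius fixes both limits, so $b_{o_0}=1$ and $O_v^\kappa=q_v$. If $\epsilon_v=-1$, it exchanges them, so $O^\kappa_v=q_v+1+\kappa(\alpha^\vee(u))^{-1}$. In this case $\kappa(\alpha^\vee(u))=\pm1$, because $\kappa$ is $\sigma_v$-invariant. In both cases we obtain the stated values.
\end{proof}

\section{The proof of Geometric Stabilisation}\label{sec:proof}

We fix an endoscopic datum of type $\kappa$ with group $H$, and write $r=r^G_H(D)$. We prove \eqref{gs} first at nodal points, then for $d>2g$, and then in general.

\subsection{Nodal points}

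\begin{proposition}\label{prop:nodalgs}
Identity \eqref{gs} holds for every $a\in\wA_H(k)$ such that $\nu(a)$ is nodal.
\end{proposition}

\begin{proof}
The points $a$ and $\nu(a)$ have the same torus $S$, and hence the same group $P^\flat$. We mark the local invariants of $a$ by a subscript $H$. We have $\sum_x(d_x-d_{H,x})=2r$. By Proposition \ref{prop:product} it therefore suffices to show, for all $v$, that
\begin{equation}\label{local}
O^\kappa_v=q_v^{(d_x-d_{H,x})/2}\,O^1_{H,v}.
\end{equation}
Take a branch $\gamma$ of $a$ at $x$, and use it for $\nu(a)$ as well. Since $\Phi_H\subset\Phi$, the point $a$ is nodal for $H$. If $d_x=0$, both sides of \eqref{local} are $1$. Otherwise let $\pm\alpha\in\Phi$ be the roots vanishing at $\gamma(0)$.

The torus $S$ is the twist of $\Tb$ by a torsor under $\Gamma_H$, and $\Gamma_H$ fixes $\kappa$. So $\gamma$ and $\widetilde\infty$ transport $\kappa$ to the same character of $\Xb_*(S)$. When $d_x=2$, Proposition \ref{prop:adelic}(c) thus gives $\kappa(\alpha^\vee(u))=\kappa(\alpha^\vee)$. This equals $1$ if and only if $\alpha\in\Phi_H$.

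Suppose $\alpha\in\Phi_H$. Then $d_{H,x}=d_x$, and for $d_x=2$ the sign $\epsilon_v$ is the same for both groups. Lemma \ref{lem:node} gives $O_v^\kappa=O^1_{H,v}$.

Suppose $\alpha\notin\Phi_H$. Then $d_{H,x}=0$, so $\gamma\in\bt(\Oo_x)$ and $d_x=2$. Lemma \ref{lem:node} gives $O_v^\kappa=q_v$ and $O^1_{H,v}=1$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $d>2g$. With the notation of Construction \ref{cons:K}, consider the complexes
\[
\Lc_1=\nu^*\Kc^\kappa_G\qquad\text{and}\qquad\Lc_2=\Kc_H^1(-r)
\]
on $\wA_H$. Their Frobenius traces are the two sides of \eqref{gs}. By Proposition \ref{prop:endo}, $\nu_*\Lc_1$ is a direct summand of $\Kc_G^\kappa$, and hence of $Rf_{G,*}\Ql$. By Corollary \ref{cor:nodal}, all supports of $\Lc_1$ and $\Lc_2$ meet the preimage of the nodal locus under $\nu$. On this open subset the traces agree, by Proposition \ref{prop:nodalgs} applied over every finite extension of $k$. Lemma \ref{lem:cont} now gives \eqref{gs} for all $a\in\wA_H(k)$.

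Now let $d$ be arbitrary, and fix $a\in\wA_H(k)$. By Chebotarev's theorem, $S$ splits at infinitely many places of $k(X)$. Choose such a place $v\neq\infty$ with $d+2\deg v>2g$. Put $D_1=D(2v)$, with square root $D'(v)$. The inclusion $D\subset D_1$ sends $a$ to a point $a_1$ of the Hitchin base with coefficients in $D_1$. It has the same torus $S$ and the same marking at $\infty$. In particular it is anisotropic, and \eqref{gs} holds for $a_1$.

We compare the product formulae for $a$ and $a_1$. The group $P^\flat$ is unchanged, and so is the character $\kappa$ of $S(\Ab)$, by Proposition \ref{prop:adelic}(c). The Kostant Higgs bundles agree away from $v$. So only the local factor at $v$ changes. There the branch $\gamma$ is multiplied by $u^2$. By Lemma \ref{lem:split}, the count for $G$ is multiplied by $q_v^{|\Phi|}$ and the count for $H$ by $q_v^{|\Phi_H|}$. The factor $q^r$ is multiplied by $q_v^{|\Phi|-|\Phi_H|}$. Hence \eqref{gs} for $a_1$ is equivalent to \eqref{gs} for $a$.
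\end{proof}

\begin{rmk}
For $d>2g$ the proof gives $[\Lc_1]=[\Lc_2]$ in the Grothendieck group. Separating weights, we find that ${}^pH^n(\Lc_1)$ and ${}^pH^{n-2r}(\Lc_2)$ have isomorphic semisimplifications for all $n$. This is the form in which the theorem is stated in \cite{N10}.
\end{rmk}

\subsection{Langlands dual groups}

\begin{proof}[Proof of Theorem \ref{nonstd}]
The identification $\wA_G\cong\wA_{\widehat G}$ comes from a $\Gamma$-equivariant isomorphism of Cartan subalgebras. It matches the reflection hyperplanes. It therefore matches the cameral covers, the nodal loci, the integers $d_x$ and the signs $\epsilon_v$.

The $\Gamma$-modules $\Xb_*(\Tb)$ and $\Xb^*(\Tb)$ are rationally isomorphic, so the tori $S$ for $G$ and $\widehat G$ are isogenous. By functoriality of N\'eron models, the neutral components of the two groups $P^\flat$ are isogenous abelian varieties. Thus $\mu(P^\flat)$ is the same for both.

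Proposition \ref{prop:product} and Lemma \ref{lem:node} now give the identity at nodal points. For $d>2g$ it extends to all points by Corollary \ref{cor:nodal} and Lemma \ref{lem:cont}. For arbitrary $d$ we pass to $D(2v)$ as above, which multiplies both sides by $q_v^{|\Phi|}$.
\end{proof}

\end{document}
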